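\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{defi}[theor]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theor]{Remark}
\newtheorem{Example}[theor]{Example}
\newtheorem{Question}[theor]{Question}

\newcommand{\CC}{\mathbb C}
\newcommand{\Aff}{\mathbf A}
\newcommand{\proj}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fw}{\mathfrak w}
\newcommand{\Gs}{\mathbf G_{\mathrm{so}}}
\newcommand{\Gt}{\mathbf G_{\mathrm{ta}}}
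\newcommand{\an}{\mathrm{an}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ass}{\operatorname{Ass}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ol}{\overline}

\begin{document}

\title[Holomorphic maps and their germs]{Holomorphic maps and their germs:
local algebraicity from compactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every holomorphic map between compact complex spaces is, in
suitable local coordinates on the source and the target, a morphism of
algebraic varieties. A single choice of coordinates on the target works along
a whole fibre. No assumption is made on the singularities of the spaces or of
the map. The same conclusion holds for one-parameter degenerations of compact
complex manifolds with smooth total space.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

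\section{Introduction}

\subsection{Analytic germs, their maps, and their algebraic models}
Complex spaces are not assumed to be reduced, and a \emph{variety} is any
scheme of finite type over $\CC$. We are interested in the following notion.

\begin{defi}
\begin{enumerate}
\item An algebraic model of a germ $(Y,y)$ of complex space is a pointed
variety $(\mathsf Y,y)$ with an isomorphism $(Y,y)\simeq(\mathsf Y^\an,y)$.
\item A holomorphic germ $f:(X,x)\to(Y,y)$ is algebraic over the model
$\mathsf Y$ if it is induced by a morphism of varieties
$\mathsf X\to\mathsf Y$, for some algebraic model $\mathsf X$ of $(X,x)$. It
is algebraic if it is so over some model of $(Y,y)$.
\end{enumerate}
\end{defi}

Whitney \cite{Wh} discovered that a germ of hypersurface may have no algebraic
model: the moduli of a non-isolated singularity can be related to each other
by a transcendental equation. His construction also gives non-algebraic maps
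between smooth germs, even finite ones.

\begin{Example}\label{whitney}
Let $(a_1,\dots,a_5)=(0,1,2,3+t,3+e^t)$, and consider the finite germ
$(\CC^3,0)\to(\CC^3,0)$ given by
\[
(t,u,v)\longmapsto
\Big(t,\;u,\;\int_0^v\prod_{i=1}^5\big(w-a_i(t)u\big)\,dw\Big).
\]
Its critical locus consists of five smooth surfaces through the $t$-axis. In
an algebraic model the cross-ratios of their tangent planes would be algebraic
functions on an algebraic curve. But they generate the field $\CC(t,e^t)$,
which has transcendence degree two.
\end{Example}

The problem studied here is whether such a germ can occur in a holomorphic map
between \emph{compact} complex spaces. The moduli in Example~\ref{whitney}
could not, because two meromorphic functions on a compact curve are
algebraically dependent. The difficulty is to show that nothing else can
prevent a germ from being algebraic.

\subsection{Known cases}

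\subsubsection{Finite determinacy}
Isolated singularities have algebraic models, by Artin \cite{Ar69} and Elkik
\cite{El}. For a map between smooth germs, Mather \cite{Ma} proved that if the
space of first order deformations, modulo coordinate changes on both sides, is
finite dimensional, then the map is equivalent to one of its Taylor
polynomials. These theorems require the phenomenon under study to be
concentrated at one point.

\subsubsection{Weaker equivalences}
Without such a hypothesis one has topological statements. Every analytic set
germ is homeomorphic to an algebraic one (Mostowski \cite{Mo}), and every
analytic function germ is topologically equivalent to a polynomial
(Bilski--Parusi\'nski--Rond \cite{BPR}).

\subsubsection{Compact spaces}
Moishezon spaces and the maps between them come from algebraic spaces
\cite{Ar70}, so all their germs are algebraic. Outside this class, the
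existence of local algebraic models has been used as a hypothesis in the study
of singular K\"ahler spaces, see for instance \cite{CGGN}. We know of no
published result which gives algebraic models for the germs of an arbitrary
holomorphic map between compact manifolds.

\section{Results and questions}

\subsection{Maps between compact spaces}
The problem has a uniform answer.

\begin{theor}\label{main}
Let $f:X\to Y$ be a holomorphic map between compact complex spaces and let
$y\in Y$. There is an algebraic model $\mathsf Y$ of $(Y,y)$ such that, for
every $x\in f^{-1}(y)$, the germ of $f$ at $x$ is algebraic over $\mathsf Y$.
\end{theor}

Taking \'etale coordinates on the models gives:

\begin{cor}
Near any point, and in suitable holomorphic coordinates on the source and the
target, a holomorphic map between compact complex manifolds is given by power
series which are algebraic over the ring of polynomials.
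\end{cor}

The proof compares two modules of differentials of the ring $\CC\{z\}$: the
holomorphic ones, and the K\"ahler differentials of the abstract ring. Their
difference carries an obstruction to algebraicity. We show, using Popescu's
theorem \cite{Po}, that the germ is algebraic when this obstruction is zero.
The obstruction is linear, so it can be tested on finite jets at the generic
points of finitely many subvarieties. There compactness makes the family of
jets \emph{bi-algebraic}, to borrow a word from functional transcendence
\cite{KUY}: its analytic dimension is the dimension of its Zariski closure.

\begin{rem}
The simplest case of Theorem~\ref{main} is that of a point $Y$, which concerns
only the germs of the space $X$. It needs neither
Proposition~\ref{horizontal} nor Section~\ref{target}. For a map, the coordinate
changes on the target may depend only on the target variables. The module of
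first order deformations of a germ is then usually not finitely generated, and
Artin's approximation theorem fails for convergent series subject to such
constraints \cite{Ga}. We get around this by gluing the obstructions along the
whole fibre and applying Grauert's direct image theorem.
\end{rem}

\subsection{Degenerations}
Example~\ref{whitney} shows that properness of $f$ is not enough. But
compactness is needed only where $f$ degenerates.

\begin{theor}\label{proper}
The conclusion of Theorem~\ref{main} holds for every proper holomorphic map
$f:X\to Y$ between complex manifolds whose set of critical values has compact
connected components. In particular it holds for every proper holomorphic map
from a complex manifold to a Riemann surface.
\end{theor}

\subsection{Projective morphisms}
In the presence of a relatively ample line bundle one can algebraize a full
neighbourhood of the fibre at once.

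\begin{cor}\label{projective}
Let $f:X\to Y$ be a holomorphic map between compact complex spaces, with $Y$
reduced. Assume that $X$ carries an $f$-ample line bundle. Then, over a
neighbourhood of any point of $Y$, the map $f$ is isomorphic to the
restriction of a projective morphism of varieties.
\end{cor}

\subsection{Questions}
We do not treat diagrams with more than one arrow, nor self-maps up to
conjugation.

\begin{Question}
Given maps $X\to X'\to X''$ of compact complex spaces, are there local models
of the three spaces for which both maps are algebraic?
\end{Question}

\begin{Question}
Let $x$ be a fixed point of an automorphism of a compact complex manifold. Is
the germ at $x$ holomorphically conjugate to a germ given by algebraic power
series?
\end{Question}

\subsection{Organization of the paper}
Section~\ref{prelim} lists the classical theorems that we use and sets up the
calculus of discontinuous derivations. Section~\ref{criterion} defines the
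obstruction and proves that its vanishing implies algebraicity.
Section~\ref{jets} contains the two bi-algebraicity statements, for the source
and for the target. The results above are deduced in Section~\ref{vanishing}.

\section{Preliminaries}\label{prelim}

\subsection{Classical tools}
Besides the proper mapping theorem of Remmert and the coherence theorem of
Grauert \cite{GR84}, we use the following facts.

\begin{enumerate}
\item[(A)] (Popescu \cite{Po}.) A regular homomorphism of noetherian rings is
a filtered colimit of smooth ones.

\item[(B)] (Chow's theorem with parameters \cite{GR58}.) Over a neighbourhood
of $b\in B$, a closed analytic subset of $B\times\proj^n$ is defined by
finitely many homogeneous polynomials with coefficients in $\cO_{B,b}$.

\item[(C)] (Primary decomposition, see \cite{Siu}.) Let $\cF$ be a coherent
sheaf. For each $d$ there is a closed analytic set of pure dimension $d$,
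possibly empty, whose branches at any point $x$ correspond to the
$d$-dimensional associated primes of $\cF_x$. For a finite module $F$ over a
noetherian ring, the map
\[
F\longrightarrow\bigoplus_{\fp\in\Ass F}F_\fp/\fp^lF_\fp
\]
is injective for large $l$.

\item[(D)] (Artin--Rees for direct images, see \cite{Ba}.) Let $g$ be proper,
$\cF$ a coherent sheaf on its source, $\cI$ a coherent ideal on its target,
and $y$ a point of the target. For each $k$ there is $n$ such that
$g_*(\cI^n\cF)_y\subset\cI_y^k(g_*\cF)_y$.
\end{enumerate}

One obtains (D) by blowing up $\cI$: the theorems of Grauert and of
Grauert--Remmert \cite{GR58} show that $\bigoplus_n g_*(\cI^n\cF)_y$ is finite
over the Rees algebra of $\cI_y$.

\subsection{Charts and presentations}\label{setting}
Until Section~\ref{end}, $g:Z\to Y$ is a proper holomorphic map of one of the
following types:
\begin{enumerate}
\item[(I)] $Z$ and $Y$ are compact complex spaces;
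\item[(II)] $Z$ and $Y$ are manifolds of bounded dimension, $Y$ is connected,
and the set of critical values of $g$ is compact.
\end{enumerate}

A \emph{chart} is a closed embedding of an open subset of $Y$ in an open
subset $P$ of $\CC^m$, with coordinates $t=(t_1,\dots,t_m)$. We still write $g$
for the resulting proper map to $P$. Given a chart, a \emph{presentation} of
$Z$ near $x$ consists of a local map $z:Z\to\CC^N$ such that $(g,z)$ is an
embedding in $\CC^m\times\CC^N$, and of generators $h=(h_1,\dots,h_c)$ of the
ideal of its image. We fix $m,N,c$ once and for all, so that charts and
presentations exist everywhere. In case (II) we take $m=\dim Y$.

Two charts differ locally by an automorphism of $\CC^m$. Two presentations
differ locally by an automorphism of $\CC^m\times\CC^N$ over $\CC^m$ and an
invertible $c\times c$ matrix of holomorphic functions. Indeed, two linear
surjections with the same finite dimensional source and the same target differ
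by an automorphism of the source. One applies this to the cotangent spaces,
resp.\ to the ideal modulo the maximal ideal, and lifts.

When $y\in Y$ and $x\in g^{-1}(y)$ are given, we centre the coordinates at
these points and write
\[
S=\CC\{t\},\qquad R=\CC\{t,z\},\qquad I=(h)\subset R,\qquad A=R/I .
\]
A prime of $R$ (resp.\ of $S$) is \emph{global} if it is the ideal of a branch
of a compact irreducible analytic subset of $Z$ (resp.\ of $Y$).

\subsection{First order deformations}
Fix a chart. Let $\cT$ be the coherent sheaf $T^1_{Z/P}$ of first order
deformations of $Z$ over $P$. Its stalks are
\[
\cT_x=\Hom_R(I,A)\Big/\sum_jA\,\partial_{z_j}
\;\subset\; M_x:=A^c\Big/\sum_jA\,\partial_{z_j}h ,
\]
the inclusion being evaluation on $h$. The descriptions attached to two
embeddings $z$ and $z'$ are identified through the embedding $(z,z')$. Sending
$\partial_{t_i}$ to the class of $\partial_{t_i}h$ defines the Kodaira--Spencer
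map $\kappa:\Theta_P\to g_*\cT$, where $\Theta_P$ is the tangent sheaf. By
Grauert's theorem
\[
\cN:=\operatorname{coker}\kappa
\]
is coherent. It is supported on $Y$.

\begin{lem}\label{global}
Let $\cI$ be a coherent ideal on $Y$. The associated primes of $\cT_x$, of
$(\cT/\cI\cT)_x$ and of $\cN_y$ are global.
\end{lem}

\begin{proof}
A change of chart replaces these sheaves by locally isomorphic ones. So the
analytic sets given by (C) glue to closed analytic subsets of $Z$ or $Y$. They
are compact. This is clear in case (I), and in case (II) they lie in the
critical locus or in its image.
\end{proof}

\subsection{Transcendental differentials}
The symbol $\Omega$ denotes K\"ahler differentials of abstract rings, and no
continuity is required of derivations. Put
\[
\Delta_{R/S}:=\ker\Big(\Omega_{R/S}\to R^N,\quad
d\varphi\mapsto(\partial_{z_j}\varphi)_j\Big).
\]
Then $\Omega_{R/S}=\Delta_{R/S}\oplus\bigoplus_jR\,dz_j$, so that
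$\Delta_{R/S}\simeq\Omega_{R/S[z]}$. Replacing the pair $S\subset R$ by
$\CC\subset S$ or $\CC\subset R$ defines $\Delta_S$ and $\Delta_R$. Thus
$\Delta_R$ is the kernel of the map from $\Omega_{R/\CC}$ to holomorphic
$1$-forms, and does not depend on the coordinates. For example
$d(e^z)-e^zdz$ is a non-zero element of $\Delta_{\CC\{z\}}$.

\begin{lem}\label{flat}
The modules $\Delta_S$, $\Delta_R$ and $\Delta_{R/S}$ are flat. For every
$R$-module $F$ the sequence
\[
0\to F\otimes_S\Delta_S\to F\otimes_R\Delta_R\to F\otimes_R\Delta_{R/S}\to0
\]
is exact.
\end{lem}

\begin{proof}
The localization of $S[z]$ at the origin is excellent and has the same
completion as $R$. Hence $S[z]\to R$ is regular \cite[Theorem 32.1]{Mat}, and
by (A) it is a filtered colimit of smooth maps. So $\Omega_{R/S[z]}$ is flat,
and the sequence of differentials of $\CC[t,z]\to S[z]\to R$ is exact on the
left. This is the required sequence for $F=R$. Its last term being flat, it
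stays exact after tensoring with $F$. The flatness of $\Delta_S$ and $\Delta_R$
is a special case of that of $\Delta_{R/S}$.
\end{proof}

\subsection{Derivations at a generic point}\label{generic}
Let $\fp\subset R$ be a global prime, attached to $\Sigma\subset Z$. Put
\[
\fq=\fp\cap S,\qquad K=\operatorname{Frac}(S/\fq)\;\subset\;
L=\operatorname{Frac}(R/\fp),
\]
and denote residue classes in $L$ by a bar. By Remmert's theorem $g(\Sigma)$ is
an irreducible analytic set, whose dimension $a$ is the generic rank of $g$ on
$\Sigma$. It follows that $V(\fq)$ is a branch of $g(\Sigma)$, and that
$V(\fp)\to V(\fq)$ is generically submersive. Write $\dim\Sigma=a+b$.

Let $\Der^\an(L/K)\subset\Der(L/K)$ be the space of derivations of the form
$\ol\varphi\mapsto\sum_jc_j\ol{\partial_{z_j}\varphi}$, with $c_j\in L$. These
are the meromorphic vector fields on $V(\fp)$ tangent to the fibres, and they
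form a space of dimension $b$. Define $\Der^\an(K/\CC)$ in the same way.

Taylor expansion along $V(\fp)$ is the ring homomorphism
\[
\epsilon:R\to L[[\tau,\zeta]],\qquad
\epsilon(\varphi)=\sum_{\mu,\nu}
\ol{\partial_t^\mu\partial_z^\nu\varphi}\;\frac{\tau^\mu\zeta^\nu}{\mu!\,\nu!}.
\]
It maps $S$ to $K[[\tau]]$, and turns $\partial_t,\partial_z$ into
$\partial_\tau,\partial_\zeta$. Number the variables so that $t_1,\dots,t_a$
are local coordinates at a general point of $V(\fq)$, and then so that
$t_1,\dots,t_a,z_1,\dots,z_b$ are local coordinates at a general point of
$V(\fp)$. The map $\epsilon$ induces
\[
\widehat{S_\fq}\simeq K[[\tau]]/(\tau_1,\dots,\tau_a),\qquad
\widehat{R_\fp}\simeq
L[[\tau,\zeta]]/(\tau_1,\dots,\tau_a,\zeta_1,\dots,\zeta_b).
\]
Indeed these are maps of complete regular local rings, bijective on residue
fields and on cotangent spaces. We obtain a local homomorphism
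$\varpi:L[[\tau,\zeta]]\to\widehat{R_\fp}$ such that $\varpi\circ\epsilon$ is
the natural map. On $K[[\tau]]$ it factors through a homomorphism
$\varpi:K[[\tau]]\to\widehat{S_\fq}$, which does not depend on $\fp$.

A derivation $D\in\Der(L/\CC)$ acts on $L[[\tau,\zeta]]$ coefficientwise. Then
\[
\delta_D:=\varpi\circ D\circ\epsilon:\;R\to\widehat{R_\fp}
\]
is a derivation which lifts $D$. Likewise $D_0\in\Der(K/\CC)$ gives
$\delta_{D_0}:S\to\widehat{S_\fq}$. If $D$ extends $D_0$, then $\delta_D$
extends $\delta_{D_0}$. In particular $\delta_D$ kills $S$ if $D$ kills $K$. We
write $\langle\delta,\cdot\rangle$ for contraction with a derivation $\delta$.

\begin{lem}\label{detect}
Let $F$ be a module over $\Lambda=R_\fp/\fp^lR_\fp$ and let
$o\in F\otimes_R\Delta_{R/S}$. Suppose that each class in
$\Der(L/K)/\Der^\an(L/K)$ contains a derivation $D$ with
$\langle\delta_D,o\rangle=0$. Then $o=0$. The same holds with
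$(\CC\subset S,\,\fq,\,K/\CC)$ in place of $(S\subset R,\,\fp,\,L/K)$.
\end{lem}

\begin{proof}
We first show that $\Delta_{R/S}\otimes L\to\Omega_{L/K}$ is injective. The
kernel of $\Omega_{R/S}\otimes L\to\Omega_{L/K}$ is the image of the cotangent
space $C$ of $R_\fp/\fq R_\fp$. This ring is regular because $S\to R$ is, and
its dimension is $N-b$. The composite $C\to\Omega_{R/S}\otimes L\to L^N$ has a
cokernel dual to $\Der^\an(L/K)$, of dimension $b$. So this composite is
injective, and the image of $C$ meets $\Delta_{R/S}\otimes L$ only in $0$.

The $\Lambda$-module $\Delta_{R/S}\otimes\Lambda$ is flat, hence free since
$\Lambda$ is artinian and local. Write $o=\sum_{i=1}^rf_i\otimes\omega_i$, where
the $\omega_i$ belong to a basis. By the first paragraph there are
$D_1,\dots,D_r\in\Der(L/K)$ dual to the images of the $\omega_i$ in
$\Omega_{L/K}$. Elements of $\Der^\an(L/K)$ vanish on $\Delta_{R/S}$, so we may
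also assume that $\langle\delta_{D_i},o\rangle=0$. The matrix
$(\langle\delta_{D_i},\omega_j\rangle)$ is the identity modulo $\fp$. It is
therefore invertible, and all the $f_i$ vanish. The proof of the last assertion
is identical.
\end{proof}

\section{An infinitesimal criterion for algebraicity}\label{criterion}

Fix $y\in Y$ and a chart. For $x\in g^{-1}(y)$ and a presentation near $x$,
consider the derivation
\[
d':R\to\Delta_R,\qquad d'\varphi=d\varphi-\sum_i\partial_{t_i}\varphi\,dt_i
-\sum_j\partial_{z_j}\varphi\,dz_j .
\]
It induces an $R$-linear map $I\to A\otimes\Delta_R$. By flatness this is an
element of $\Hom_R(I,A)\otimes\Delta_R$.

\begin{defi}
The obstruction $o_x\in\cT_x\otimes_R\Delta_R$ is the class of this element.
Its image under the injection into $M_x\otimes_R\Delta_R$ is the class of
$d'h$.
\end{defi}

The next proof combines two known devices. The first is to view an analytic
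solution of algebraic equations as a section of a smooth algebraic family,
following P\l oski \cite{Pl}, in the two-step form provided by Popescu's theorem
(see \cite{Te}). It is also at the basis of \cite{Mo} and \cite{BPR}. The
second is to trivialize a family by flows which preserve its ideal, as in
\cite{Ep}.

\begin{prop}\label{integrate}
Suppose that there are $\omega_1,\dots,\omega_m\in\Delta_S$ such that
\begin{equation}\label{goal}
o_x=\sum_i\kappa(\partial_{t_i})_x\otimes\omega_i
\qquad\text{for all }x\in g^{-1}(y).
\end{equation}
Then $(\CC^m,0)$ has an algebraic model $\mathsf P$ over which all the germs
$g:(Z,x)\to(\CC^m,0)$, $x\in g^{-1}(y)$, are algebraic.
\end{prop}

\begin{proof}
Put $\alpha_i=dt_i+\omega_i\in\Omega_{S/\CC}$. At a point $x$, equation
\eqref{goal} says that there are $\beta_j\in dz_j+\Delta_R$ with
\begin{equation}\label{pfaff}
dh_k\in\sum_iR\,\alpha_i+\sum_jR\,\beta_j+(h)\,\Omega_{R/\CC},
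\qquad 1\le k\le c .
\end{equation}
The holomorphic forms underlying $\alpha_i$ and $\beta_j$ are $dt_i$ and $dz_j$.

\medskip\noindent\textbf{Step 1}: descent to smooth varieties.

\smallskip\noindent
K\"ahler differentials commute with filtered colimits. So by (A) there is a
smooth $S[z]$-algebra $B_x$, with a map to $R$, over which the $h_k$, the
$\beta_j$ and the relations \eqref{pfaff} are defined. The algebra $B_x$ is
finitely presented. Hence the map $B_x\to R$ is given by holomorphic functions
on a neighbourhood $U_x$ of $x$. We choose $U_x$ so small that $h$ generates the
ideal of $Z$ there and that $\beta_j$ pulls back to the holomorphic form $dz_j$
there. Finitely many $U_x$ cover the compact fibre $g^{-1}(y)$.

Now apply (A) to $\CC[t]\to S$. The forms $\alpha_i$, the finitely many algebras
$B_x$, and the data $h$, $\beta$, \eqref{pfaff} on them all descend to a single
smooth $\CC[t]$-algebra mapping to $S$. We obtain a smooth variety $\mathsf V_0$
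with algebraic $1$-forms $\alpha_i$, and a holomorphic germ
$\sigma_0:(\CC^m,0)\to\mathsf V_0$ with $\sigma_0^*\alpha_i=dt_i$. For each point
of $g^{-1}(y)$ we also obtain:
\begin{itemize}
\item a smooth morphism $\mathsf V\to\mathsf V_0$, with regular functions
$\tilde h_k$ and algebraic $1$-forms $\beta_j$ on $\mathsf V$ which satisfy the
analogue of \eqref{pfaff};
\item a holomorphic germ $\sigma:(\CC^{m+N},0)\to\mathsf V$ lying over $\sigma_0$,
with $\sigma^*\tilde h=h$ and $\sigma^*\beta_j=dz_j$.
\end{itemize}

\medskip\noindent\textbf{Step 2}: analytic trivialization.

\smallskip\noindent
We work near $\sigma_0(0)$ and $\sigma(0)$. The distribution $\ker\alpha$ on
$\mathsf V_0$ is complementary to the image of $\sigma_0$, and the distribution
$\ker(\alpha,\beta)$ on $\mathsf V$ is complementary to the image of $\sigma$.
The $\beta_j$ are independent on the fibres of $\mathsf V\to\mathsf V_0$, since
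they are independent on the vertical vectors $\sigma_*\partial_{z_j}$.

Choose once and for all a holomorphic frame $v_1,\dots,v_r$ of $\ker\alpha$. Lift
each $v_i$ to $\mathsf V$, and correct the lift by a vertical field so that it
lies in $\ker(\alpha,\beta)$. Complete the lifts to a frame of
$\ker(\alpha,\beta)$ by vertical fields $w_1,\dots,w_s$. Starting from the images
of $\sigma_0$ and $\sigma$, follow successively the flows of the $w_j$, then those
of the $v_i$ or of their lifts. This gives isomorphisms of germs
\[
\CC^m\times\CC^r\simeq\mathsf V_0^\an,\qquad
\CC^{m+N}\times\CC^r\times\CC^s\simeq\mathsf V^\an ,
\]
under which $\mathsf V\to\mathsf V_0$ is the coordinate projection. By
\eqref{pfaff}, a vector field in $\ker(\alpha,\beta)$ preserves the ideal
$(\tilde h)$, and so does its flow. In the new coordinates $(\tilde h)$ is
therefore the pull-back of $I$ by the projection to $\CC^{m+N}$.

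\medskip\noindent\textbf{Step 3}: algebraic slices.

\smallskip\noindent
Choose a smooth locally closed subvariety $\mathsf P\subset\mathsf V_0$ through
$\sigma_0(0)$, with the same tangent space as $\sigma_0$. The projection
$\mathsf P^\an\to\CC^m$ of Step 2 is a local isomorphism. This is our model, and
it does not depend on the point of the fibre. Choose similarly a smooth
subvariety $\mathsf Q\subset\mathsf V\times_{\mathsf V_0}\mathsf P$ through
$\sigma(0)$, with the same tangent space as $\sigma$. The projection
$\mathsf Q^\an\to\CC^{m+N}$ is a local isomorphism lying over the previous one.
It identifies the subscheme $\{\tilde h=0\}$ of $\mathsf Q$ with $Z$.
\end{proof}

\section{Bi-algebraicity of the families of jets}\label{jets}

\subsection{Families of orbits}

\begin{lem}\label{orbit}
Let $\pi:\Xi\to B$ be a proper holomorphic map, with $\Xi$ reduced. Let
$\mathbf G$ be a connected linear algebraic group acting on a smooth
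quasi-projective variety $H$, with projective closure $\ol H$. Let $(U_\lambda)$
be an open cover of $\Xi$, and let $j_\lambda:U_\lambda\dashrightarrow\ol H$ be
meromorphic maps, generically with values in $H$. Assume that:
\begin{enumerate}
\item $j_\lambda(p)$ and $j_\mu(p)$ lie in the same orbit for general
$p\in U_\lambda\cap U_\mu$;
\item the maps $\Phi_\lambda(\gamma,p)=(\pi(p),\gamma j_\lambda(p))$ have the same
generic rank $\rho$ on all the irreducible components of all the
$\mathbf G\times U_\lambda$.
\end{enumerate}
Then the closure $W\subset B\times\ol H$ of the union of their images is analytic
of pure dimension $\rho$. For general $p\in U_\lambda$ it is smooth at
$\Phi_\lambda(1,p)$, and its tangent space there is the image of
$d\Phi_\lambda$.

If $\Xi$ is irreducible, then (1) implies (2).
\end{lem}

\begin{proof}
Let $\ol{\mathbf G}$ be a projective closure of $\mathbf G$. The map
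$(\gamma,p)\mapsto(p,\gamma j_\lambda(p))$ is meromorphic on
$\ol{\mathbf G}\times U_\lambda$, and its graph is proper over
$U_\lambda\times\ol H$. By Remmert's theorem the closure of its image is analytic.
By (1) these closures glue to a closed analytic set
$\Gamma\subset\Xi\times\ol H$. The map $\Gamma\to B\times\ol H$ is proper with
image $W$, and by (2) it has generic rank $\rho$ on each component of $\Gamma$. So
$W$ is analytic of pure dimension $\rho$.

As $\Phi_\lambda$ has generic rank $\rho$, a general $(\gamma,p)$ is mapped
submersively to the smooth locus of $W$. By equivariance we may take $\gamma=1$.
Finally, (1) shows that the generic ranks agree on overlaps. If $\Xi$ is
irreducible, its smooth locus is connected and (2) follows.
\end{proof}

\subsection{Jets on the source}
Fix $l\ge2$ and let
\[
J=\big(\CC[\tau,\zeta]/(\tau,\zeta)^l\big)^c .
\]
Two connected algebraic groups act linearly on $J$. The group $\Gs$ is induced
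by the automorphisms of $(\CC^{m+N},0)$ fixing $\tau$ and by the invertible
$c\times c$ matrices of functions. The group $\Gt$ is induced by the
automorphisms of $(\CC^m,0)$, acting on $\tau$ alone.

Let $\Sigma\subset Z$ be a compact irreducible analytic subset. Given a chart, let
$B$ be the part of $g(\Sigma)$ in it. A presentation defines a holomorphic map
$j$ from an open subset of $\Sigma$ to $J$, sending $p$ to the Taylor polynomial
of $h$ at $p$. By Section~\ref{setting}, a change of presentation multiplies $j$
by a holomorphic map to $\Gs$. A change of chart multiplies it by a holomorphic
map to $\Gt$ which depends only on $g(p)$. So the generic rank of
$(\gamma,p)\mapsto(g(p),\gamma j(p))$, $\gamma\in\Gs$, is independent of these
choices. It is constant along $\Sigma$, which is irreducible.

Lemma~\ref{orbit} thus applies to $\Sigma\cap g^{-1}(B)\to B$ and $\Gs$. It gives
an analytic set
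\[
W_\Sigma\subset B\times J
\]
whose closure in $B\times\ol J$ is analytic too. Let $y\in B$, and let $\fq$ be the
ideal of a branch of $B$ at $y$, with field $K$. By (B), $W_\Sigma$ is defined near
$y$ by polynomials on $J$ with coefficients in $S$. Let
\[
\fw_\Sigma\subset K[J]
\]
be the radical of the ideal which they generate. These data are defined over a
finitely generated $\CC$-subalgebra of $K$. By generic flatness, and generic
reducedness in characteristic zero, we have for every $e$:
\begin{equation}\label{special}
\parbox{0.85\textwidth}{for general $s\in V(\fq)$, the part of degree $\le e$ of
$\fw_\Sigma$ specializes to the space $E_\Sigma(s)$ of polynomials of degree
$\le e$ vanishing on the fibre $W_{\Sigma,s}$.}
\end{equation}

Let $\fp$ be the ideal of a branch of $\Sigma$ at a point $x\in g^{-1}(y)$, with
$\fp\cap S=\fq$. Then $j$ defines a point of $J\otimes L$, namely the truncation of
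$\epsilon(h)$, at which $\fw_\Sigma$ vanishes.

\begin{prop}\label{vertical}
A vector $v\in J\otimes L$ satisfies $dF_j(v)=0$ for all $F\in\fw_\Sigma$ if and
only if
\[
v\in(\Lie\Gs\otimes L)\cdot j+\Der^\an(L/K)\,j .
\]
In particular, each class in $\Der(L/K)/\Der^\an(L/K)$ contains a derivation $D$
with $Dj\in(\Lie\Gs\otimes L)\cdot j$.
\end{prop}

\begin{proof}
Let $p\in V(\fp)$ be general and let $s=g(p)$. By Lemma~\ref{orbit}, $W_\Sigma$ is
smooth at $(s,j(p))$, with tangent space spanned by $\Lie\Gs\cdot j(p)$ and the
image of $T_p\Sigma$. As $\Sigma\to B$ is submersive at $p$, the fibre
$W_{\Sigma,s}$ is smooth at $j(p)$. Its tangent space is spanned by
$\Lie\Gs\cdot j(p)$ and by the derivatives of $j$ along the fibre of $\Sigma\to B$.
By \eqref{special}, both subspaces of $J\otimes L$ in the statement specialize at
$p$ to this tangent space. Hence they are equal.

If $D\in\Der(L/K)$, applying $D$ to $F(j)=0$ gives $dF_j(Dj)=0$. The last
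assertion follows.
\end{proof}

\subsection{Jets on the target}
We apply Lemma~\ref{orbit} a second time, now to the family of varieties
$W_{\Sigma,s}$. This produces a single infinitesimal change of coordinates on the
target which serves for several points of the source.

\begin{prop}\label{horizontal}
Let $\fq\subset S$ be a global prime. For $1\le\nu\le r$, let $\fp_\nu$ be a global
prime at a point $x_\nu\in g^{-1}(y)$, lying over $\fq$, with field $L_\nu$ and jet
$j_\nu\in J\otimes L_\nu$. Then each class in $\Der(K/\CC)/\Der^\an(K/\CC)$ contains
a derivation $D_0$ with the following property: there are
$\xi\in\Lie\Gt\otimes K$ and extensions $D_\nu\in\Der(L_\nu/\CC)$ of $D_0$ such that
\[
D_\nu j_\nu-\xi\cdot j_\nu\in(\Lie\Gs\otimes L_\nu)\cdot j_\nu ,
\qquad1\le\nu\le r .
\]
\end{prop}

\begin{proof}
Let $\Sigma_\nu\subset Z$ and $\Sigma'\subset Y$ be the compact irreducible sets
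attached to $\fp_\nu$ and $\fq$. By Section~\ref{generic}, $g(\Sigma_\nu)=\Sigma'$.
Choose $e$ such that each $\fw_{\Sigma_\nu}$ is generated by its part $E_\nu$ of
degree $\le e$. In any chart, consider
\[
s\longmapsto E(s):=\big(E_{\Sigma_1}(s),\dots,E_{\Sigma_r}(s)\big).
\]
Statement \eqref{special} is valid for every branch of $\Sigma'$ at every point. It
shows that the generic dimensions of the $E_{\Sigma_\nu}(s)$ are locally constant,
hence constant, on the smooth locus of $\Sigma'$. It also shows that $E$ defines a
meromorphic map to a product $H$ of Grassmannians. A change of chart moves $E(s)$
within its $\Gt$-orbit.

Apply Lemma~\ref{orbit} to $\Gt$ and to the map from the compact space $\Sigma'$
to a point. We get a closed analytic subset $W'\subset H$, which is algebraic by
Chow's theorem. The point $E=(E_1,\dots,E_r)\in H(K)$ lies on $W'$. Specializing at
a general point of $V(\fq)$ as above shows that
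\[
T_EW'=(\Lie\Gt\otimes K)\cdot E+\Der^\an(K/\CC)\,E .
\]
Let $D_0\in\Der(K/\CC)$. The equations of $W'$ have coefficients in $\CC$, so
$D_0E\in T_EW'$. After subtracting an analytic derivation from $D_0$ we therefore
have $D_0E=\xi\cdot E$, for some $\xi\in\Lie\Gt\otimes K$. Explicitly, if $F^{D_0}$ is
obtained from $F$ by applying $D_0$ to the coefficients, then
\[
F^{D_0}-\xi\cdot F\in E_\nu\quad\text{for all }F\in E_\nu,
\qquad\text{where }(\xi\cdot F)(j)=-dF_j(\xi\cdot j).
\]
Evaluating at $j_\nu$ gives $F^{D_0}(j_\nu)=-dF_{j_\nu}(\xi\cdot j_\nu)$.

Let $D_\nu$ be any extension of $D_0$ to $L_\nu$. Applying it to $F(j_\nu)=0$ gives
\[
0=F^{D_0}(j_\nu)+dF_{j_\nu}(D_\nu j_\nu)=dF_{j_\nu}(D_\nu j_\nu-\xi\cdot j_\nu).
\]
This holds for all $F\in E_\nu$, hence for all $F\in\fw_{\Sigma_\nu}$. By
Proposition~\ref{vertical} we can subtract from $D_\nu$ an element of
$\Der^\an(L_\nu/K)$ so as to reach the conclusion. This does not change the
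restriction of $D_\nu$ to $K$.
\end{proof}

\subsection{From jets to the obstruction}

\begin{lem}\label{transfer}
Let $\fp\subset R$ be a global prime over $\fq$. Let $D\in\Der(L/\CC)$ extend
$D_0\in\Der(K/\CC)$, and let $\xi\in\Lie\Gt\otimes K$, acting on $J$ as the vector
field $\sum_i\xi_i(\tau)\partial_{\tau_i}$. If
$Dj-\xi\cdot j\in(\Lie\Gs\otimes L)\cdot j$, then
\[
\langle\delta_D,o_x\rangle=
\sum_i\big(\varpi(\xi_i)-\delta_{D_0}(t_i)\big)\,\kappa(\partial_{t_i})_x
\qquad\text{in }M_x\otimes R_\fp/\fp^lR_\fp .
\]
The coefficients on the right lie in $\widehat{S_\fq}$ and depend only on $D_0$ and
the $\xi_i$.
\end{lem}

\begin{proof}
The hypothesis says that, modulo $(\tau,\zeta)^l$,
\[
D\epsilon(h)\equiv\sum_i\xi_i\,\epsilon(\partial_{t_i}h)
+\sum_ju_j\,\epsilon(\partial_{z_j}h)+U\epsilon(h)
\]
for some $u_j\in L[[\tau,\zeta]]$ and some matrix $U$ over $L[[\tau,\zeta]]$. Apply
$\varpi$. In $M_x\otimes R_\fp/\fp^lR_\fp$ the last two terms vanish, so
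$\delta_Dh=\sum_i\varpi(\xi_i)\partial_{t_i}h$ there. On the other hand, by the
definition of $d'$, the element $\langle\delta_D,o_x\rangle$ is the class of
$\delta_Dh-\sum_i\delta_D(t_i)\partial_{t_i}h$.
\end{proof}

\section{Vanishing of the obstruction}\label{vanishing}

We fix $y\in Y$ and a chart, and we prove \eqref{goal}.

\subsection{The obstruction comes from the target}
By Lemma~\ref{flat}, $\cT_x\otimes_S\Delta_S$ is a submodule of
$\cT_x\otimes_R\Delta_R$.

\begin{prop}\label{descend}
There is an element $o\in(g_*\cT)_y\otimes_S\Delta_S$ whose germ at each
$x\in g^{-1}(y)$ is $o_x$, for every presentation near $x$.
\end{prop}

\begin{proof}
Let $o'_x$ be the image of $o_x$ in $\cT_x\otimes\Delta_{R/S}$. Let
$\fp\in\Ass\cT_x$, which is global by Lemma~\ref{global}, and let $l\ge2$. We use
Proposition~\ref{vertical}, then Lemma~\ref{transfer} with $D_0=0$ and $\xi=0$. They
show that the image of $o'_x$ in
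$(M_x\otimes R_\fp/\fp^lR_\fp)\otimes\Delta_{R/S}$ satisfies the hypothesis of
Lemma~\ref{detect}. So this image is zero. By (C) and the Artin--Rees lemma, the map
\[
\cT_x\longrightarrow\bigoplus_{\fp\in\Ass\cT_x}M_x\otimes R_\fp/\fp^lR_\fp
\]
is injective for large $l$. It stays so after tensoring with the flat module
$\Delta_{R/S}$. Hence $o'_x=0$, and $o_x\in\cT_x\otimes_S\Delta_S$ by
Lemma~\ref{flat}.

This element does not depend on the embedding $z$. Indeed, if $(t,z')$ is another
system of coordinates of $R$, the two derivations $d'$ differ by
$\varphi\mapsto\sum_j\partial_{z'_j}\varphi\;d'z'_j$, whose class in
$\cT_x\otimes\Delta_R$ is zero. If one adds a variable $w$ and the equation $w=0$, then
$d'w=0$ and $d'h$ is unchanged. Any two embeddings are related to their product by
these two operations.

Write $o_x=\sum_i\theta_i\otimes\eta_i$, with $\theta_i\in\cT_x$ and
$\eta_i\in\Delta_S$. This amounts to finitely many identities in $\Omega_{R/\CC}$. Each
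of them already holds in the module of K\"ahler differentials of the ring of
holomorphic functions on some neighbourhood of $x$. So the same formula gives
$o_{x'}$ for all $x'\in g^{-1}(y)$ near $x$. The $o_x$ thus form a section of the sheaf
$\cT|_{g^{-1}(y)}\otimes_S\Delta_S$, where the restriction is the topological one.

By Lazard's theorem the flat module $\Delta_S$ is a filtered colimit of finite free
modules. Sections over the compact space $g^{-1}(y)$ commute with filtered colimits,
and $\Gamma(g^{-1}(y),\cT)=(g_*\cT)_y$ because $g$ is proper. So our section belongs to
$(g_*\cT)_y\otimes_S\Delta_S$.
\end{proof}

\subsection{Vanishing on the target}\label{target}

\begin{prop}\label{zero}
The image of $o$ in $\cN_y\otimes_S\Delta_S$ is zero. Equivalently, \eqref{goal} holds
for some $\omega_1,\dots,\omega_m\in\Delta_S$.
\end{prop}

\begin{proof}
The $S$-module $\cN_y$ is finite and $\Delta_S$ is flat. By (C) it is enough to show
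that, for $\fq\in\Ass\cN_y$ and $k\ge1$, the image of $o$ in
\begin{equation}\label{test}
(\cN_y/\fq^k\cN_y)_\fq\otimes_S\Delta_S
\end{equation}
is zero. By Lemma~\ref{global}, $\fq$ is the ideal of a branch of a compact irreducible
set $\Sigma'\subset Y$. Let $\cI$ be the ideal sheaf of $\Sigma'$; its stalk at $y$
localizes to $\fq S_\fq$. Choose $n$ as in (D), and put
\[
Q:=(g_*\cT)_y\big/g_*(\cI^n\cT)_y\;\subset\;\Gamma\big(g^{-1}(y),\cT/\cI^n\cT\big).
\]
Then $Q_\fq$ has finite length over $S_\fq$ and surjects onto $(\cN_y/\fq^k\cN_y)_\fq$.

\medskip\noindent\textbf{Step 1}: finitely many jets detect $Q_\fq$.

\smallskip\noindent
Let $q\in Q$ have non-zero image in $Q_\fq$. There is a point $x\in g^{-1}(y)$ at which
the germ $q_x$ is killed by no element of $S\setminus\fq$. Otherwise, the fibre being
compact, a finite product of such elements would kill $q$. So some minimal prime
$\fp$ of the annihilator of $q_x$ in $R$ is disjoint from $S\setminus\fq$. It contains
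$\cI_y$, hence $\fp\cap S=\fq$. It is associated to $(\cT/\cI^n\cT)_x$, hence global.
For large $l_0$, the image of $q$ in
\[
\big(\cT_x/(\cI^n+\fp^{l_0})\cT_x\big)_\fp
\]
is non-zero. Since $Q_\fq$ has finite length, there are finitely many such pairs
$(x_\nu,\fp_\nu)$ and an integer $l_0$ for which
\begin{equation}\label{inject}
Q_\fq\longrightarrow\bigoplus_\nu
\big(\cT_{x_\nu}/(\cI^n+\fp_\nu^{l_0})\cT_{x_\nu}\big)_{\fp_\nu}
\end{equation}
is injective. By Artin--Rees we can choose $l\ge2$ with
$\cT_{x_\nu}\cap\fp_\nu^lM_{x_\nu}\subset\fp_\nu^{l_0}\cT_{x_\nu}$ for all $\nu$. These
inclusions persist after localization and completion at $\fp_\nu$.

\medskip\noindent\textbf{Step 2}: contraction with derivations.

\smallskip\noindent
Take any class in $\Der(K/\CC)/\Der^\an(K/\CC)$. Let $D_0$, $\xi$ and the $D_\nu$ be given
by Proposition~\ref{horizontal}, for the primes $\fp_\nu$ and the order $l$. Consider
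\[
u:=\langle\delta_{D_0},o\rangle
-\sum_i\big(\varpi(\xi_i)-\delta_{D_0}(t_i)\big)\,\kappa(\partial_{t_i})
\;\in\;(g_*\cT)_y\otimes_S\widehat{S_\fq}.
\]
The derivation $\delta_{D_\nu}$ extends $\delta_{D_0}$, and $o_{x_\nu}$ is the germ of $o$.
So $\langle\delta_{D_0},o\rangle$ maps to $\langle\delta_{D_\nu},o_{x_\nu}\rangle$. By
Lemma~\ref{transfer} and the choice of $l$, the element $u$ has zero image in every
summand of \eqref{inject}. Hence $u$ is zero in $Q_\fq$, and $\langle\delta_{D_0},o\rangle$ is
zero in $(\cN_y/\fq^k\cN_y)_\fq$. By the second part of Lemma~\ref{detect}, the image of
$o$ in \eqref{test} is zero.
\end{proof}

\subsection{Proof of Theorems~\ref{main} and~\ref{proper}}\label{end}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $Z=X\sqcup Y$, and let $g:Z\to Y$ be $f$ on $X$ and the identity on $Y$. This map is
of type (I). By Propositions~\ref{zero} and~\ref{integrate}, there is a model
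$\mathsf P$ of $(\CC^m,0)$ over which all the germs of $Z$ along $g^{-1}(y)$ are algebraic.

In particular the embedding $(Y,y)\subset(\CC^m,0)$ comes from a morphism
$\mathsf Y\to\mathsf P$, which is unramified at $y$. After passing to \'etale
neighbourhoods we may assume that it is a closed immersion. Let $x\in f^{-1}(y)$, and
let $\mathsf X\to\mathsf P$ be a model of $(X,x)\to(\CC^m,0)$. The equations of
$\mathsf Y$ vanish in the analytic local ring of $X$ at $x$. By faithful flatness they
vanish in $\cO_{\mathsf X,x}$. So $\mathsf X\to\mathsf P$ factors through $\mathsf Y$ near $x$,
and the resulting morphism induces $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{proper}]
The set of critical values is closed and analytic. If it does not contain $y$, there is
nothing to prove. Otherwise replace $Y$ by a connected, relatively compact
neighbourhood of its component through $y$, meeting no other component. Then $f$ is of
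type (II), and we conclude by Propositions~\ref{zero} and~\ref{integrate}. If $Y$ is a
Riemann surface, the critical values are isolated by the theorems of Remmert and Sard.
\end{proof}

\subsection{Projective morphisms: proof of Corollary~\ref{projective}}

\begin{proof}
Using a power of the given line bundle, write $X=\operatorname{Projan}\cA$. Here $\cA$ is
a graded $\cO_Y$-algebra of finite presentation, with $\cA_0=\cO_Y$, generated by
$\cA_1$. Let $y\in Y$, and choose $e\ge1$ such that the relations of $\cA$ near $y$ are
generated in degree $\le e$. Apply Theorem~\ref{main} to the finite map
$\operatorname{Specan}(\cA/\cA_{>e})\to Y$, which has a single point over $y$. We obtain
a model $\mathsf Y$, with henselian local ring $\cO^h$, and a finite $\cO^h$-algebra $C$
such that
\[
C\otimes_{\cO^h}\cO_{Y,y}\simeq(\cA/\cA_{>e})_y .
\]
Since $Y$ is reduced, the nilradical of the right-hand side is its part of positive
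degree. The associated graded algebra is again $(\cA/\cA_{>e})_y$. The map
$\cO^h\to\cO_{Y,y}$ is regular, so this base change commutes with taking the nilradical
and the associated graded algebra. Hence $(\cA/\cA_{>e})_y$ is defined over $\cO^h$ as a
graded algebra.

Now $\cA_y$ is the quotient of $\operatorname{Sym}\cA_{1,y}$ by the ideal generated by the
kernels of $\operatorname{Sym}^i\cA_{1,y}\to\cA_{i,y}$ for $i\le e$. So it is also defined
over $\cO^h$. Being finitely presented, it is defined over an \'etale neighbourhood of $y$
in $\mathsf Y$, and the isomorphism of stalks extends to an analytic neighbourhood of
$y$. Taking $\operatorname{Proj}$ gives the required morphism.
\end{proof}

\begin{thebibliography}{CGGN}

\bibitem[Ar69]{Ar69} M. Artin, \emph{Algebraic approximation of structures over complete
local rings}, Publ. Math. IH\'ES \textbf{36} (1969).

\bibitem[Ar70]{Ar70} M. Artin, \emph{Algebraization of formal moduli II. Existence of
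modifications}, Ann. of Math. \textbf{91} (1970).

\bibitem[Ba]{Ba} C. B\u anic\u a, \emph{Le compl\'et\'e formel d'un espace analytique le long
d'un sous-espace: un th\'eor\`eme de comparaison}, Manuscripta Math. \textbf{6} (1972).

\bibitem[BPR]{BPR} M. Bilski, A. Parusi\'nski, G. Rond, \emph{Local topological algebraicity
of analytic function germs}, J. Algebraic Geom. \textbf{26} (2017).

\bibitem[CGGN]{CGGN} B. Claudon, P. Graf, H. Guenancia, P. Naumann, \emph{K\"ahler spaces
with zero first Chern class: Bochner principle, Albanese map and fundamental groups},
J. Reine Angew. Math. \textbf{786} (2022).

\bibitem[El]{El} R. Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau
hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. \textbf{6} (1973).

\bibitem[Ep]{Ep} R. Ephraim, \emph{Isosingular loci and the Cartesian product structure of
complex analytic singularities}, Trans. Amer. Math. Soc. \textbf{241} (1978).

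\bibitem[Ga]{Ga} A. M. Gabrielov, \emph{Formal relations between analytic functions},
Funct. Anal. Appl. \textbf{5} (1971).

\bibitem[GR58]{GR58} H. Grauert, R. Remmert, \emph{Bilder und Urbilder analytischer Garben},
Ann. of Math. \textbf{68} (1958).

\bibitem[GR84]{GR84} H. Grauert, R. Remmert, \emph{Coherent analytic sheaves}, Springer, 1984.

\bibitem[KUY]{KUY} B. Klingler, E. Ullmo, A. Yafaev, \emph{Bi-algebraic geometry and the
Andr\'e--Oort conjecture}, Proc. Sympos. Pure Math. \textbf{97.2} (2018).

\bibitem[Ma]{Ma} J. N. Mather, \emph{Stability of $C^\infty$ mappings III. Finitely
determined map-germs}, Publ. Math. IH\'ES \textbf{35} (1968).

\bibitem[Mat]{Mat} H. Matsumura, \emph{Commutative ring theory}, Cambridge University Press,
1986.

\bibitem[Mo]{Mo} T. Mostowski, \emph{Topological equivalence between analytic and algebraic
sets}, Bull. Polish Acad. Sci. Math. \textbf{32} (1984).

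\bibitem[P\l]{Pl} A. P\l oski, \emph{Note on a theorem of M. Artin}, Bull. Acad. Polon. Sci.
\textbf{22} (1974).

\bibitem[Po]{Po} D. Popescu, \emph{General N\'eron desingularization and approximation},
Nagoya Math. J. \textbf{104} (1986).

\bibitem[Siu]{Siu} Y.-T. Siu, \emph{Noether--Lasker decomposition of coherent analytic
subsheaves}, Trans. Amer. Math. Soc. \textbf{135} (1969).

\bibitem[Te]{Te} B. Teissier, \emph{R\'esultats r\'ecents sur l'approximation des morphismes
en alg\`ebre commutative}, S\'eminaire Bourbaki, Exp. 784, Ast\'erisque \textbf{227} (1995).

\bibitem[Wh]{Wh} H. Whitney, \emph{Local properties of analytic varieties}, in Differential
and Combinatorial Topology, Princeton University Press, 1965.

\end{thebibliography}

\end{document}
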